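\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\begin{document}

\newtheorem{thm}{Theorem}
\newtheorem{co}{Corollary}
\newcommand{\E}{\mathbb{E}}

\begin{center}
\begin{huge}The Schatten Class $S_a$ ($a\neq 2$) Does Not Coarsely Embed Into a Banach Lattice of Finite Cotype\end{huge}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

Let $(M,d)$ and $(M',d')$ be metric spaces. By a {\sl coarse embedding\/} of $M$ into $M'$ we mean a map $f$, continuous or not, for which one can find non-decreasing $\varphi_1,\varphi_2:[0,\infty)\to[0,\infty)$ with

\begin{enumerate}
\item $\varphi_1(d(u,v))\leq d'(f(u),f(v))\leq\varphi_2(d(u,v))$ for all $u,v\in M$,
\item $\lim_{t\to\infty}\varphi_1(t)=\infty$.
\end{enumerate}

\noindent A {\sl uniform embedding\/} is an injection which is uniformly continuous together with its inverse. For $0<\alpha<1$, the {\sl $\alpha$-snowflake\/} of $M$ is $(M,d^\alpha)$.

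Johnson and Randrianarivony \cite{JR} proved that $\ell_p$ has no coarse embedding into a Hilbert space when $p>2$. Following \cite{AMM}, they used positive definite functions to turn a coarse embedding into linear information. Randrianarivony \cite{R} went on to show that the Banach spaces which coarsely embed into a Hilbert space are, up to isomorphism, those contained in $L_0$. The method is not available when the target is $L_p$ with $p>2$. For such targets Mendel and Naor \cite{MN2} showed that cotype is an obstruction (see also \cite{EMN}), and Kalton \cite{K} found obstructions connected with reflexivity. These results do not exclude, say, a coarse embedding of the Schatten class $S_3$ into $L_p$ for large $p$, and the commutative space $L_a$ does coarsely embed into $L_p$ whenever $a\leq p$ \cite{MN1}. We show here that a coarse embedding into any $L_p$, or into any Banach lattice of finite cotype, forces the embedded space to satisfy a {\sl linear\/} inequality which reflects the lattice structure of the target.

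Let $X$ be a real Banach space, and let $p_X\in[1,2]$ be the supremum of those $p$ for which $X$ has type $p$. For $0<r,q<\infty$, say that $X$ has {\sl property $D(r,q)$\/} if there is a constant $C$ such that any two finite families $(x_i)$, $(y_j)$ in $X$ with
\begin{equation}\label{scalar}
\Big(\sum_i|\xi(x_i)|^q\Big)^{1/q}\leq\Big(\sum_j|\xi(y_j)|^r\Big)^{1/r}\quad\text{for all }\xi\in X^*
\end{equation}
also satisfy
\begin{equation}\label{vector}
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\leq C\Big(\sum_j\|y_j\|^r\Big)^{1/r}.
\end{equation}
Subspaces of $r$-convex, $q$-concave lattices have this property, because (\ref{scalar}) then holds pointwise. For $q=r$ it is the criterion of \cite{LP} for being isomorphic to a subspace of $L_r$. For $q\geq2$ it implies cotype $q$, by Khintchine's inequality, but it is much stronger. It belongs to the circle of ideas of Gordon and Lewis \cite{GL} and Pisier \cite{P1}; the case $r=1$ is studied, in terms of summing operators, in \cite{CN}.

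Recall that a Banach lattice has finite cotype exactly when it is $q_0$-concave for some finite $q_0$. Our main result is the following.

\begin{thm}\label{lattice}
Suppose that a Banach space $X$ embeds coarsely or uniformly into a $q_0$-concave Banach lattice, where $1\leq q_0<\infty$. Then $X$ has property $D(r,q)$ for all $q>q_0$ and all $0<r<p_X$.
\end{thm}

We deduce this from an argument which applies to many targets that are not lattices. As in \cite{P3}, call $Z$ {\sl strictly $\theta$-Hilbertian\/} ($0<\theta\leq1$) if it is a complex interpolation space $[Z_0,H]_\theta$ with $H$ a Hilbert space. Examples are $L_b$ and $S_b$ for $1<b<\infty$, with $\theta=2/\max\{b,b/(b-1)\}$.

\begin{thm}\label{theta}
Let $Z$ be strictly $\theta$-Hilbertian.

{\rm(a)} Let $0<\alpha<1$, and suppose that $X$ has a coarse embedding into $Z$ with $\varphi_2(t)=O(t^\alpha)$ as $t\to\infty$. Then $X$ has property $D(r,q)$ for all $q>2\alpha/\theta$ and all $0<r<p_X$.

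{\rm(b)} Suppose that $X$ embeds coarsely or uniformly into $Z$, and let $q>2/\theta$. Then there is $c>0$ with the following property. Let $E\subset X$ have finite dimension $d\geq2$, let $x$ be a random unit vector in $E$ taking finitely many values, and let $W$ be a random vector in $E$ with $\E\|W\|\leq1$. If
$$\big|\E e^{i\xi(W)}\big|^2\;\E|\xi(x)|^q\leq\Big(\frac{c}{\log d}\Big)^q\quad\text{for all }\xi\in E^*,$$
then there is a real linear map $L:E\to Z$ with $\|L\|\leq1$ and $\E\|Lx\|^2\geq c$.
\end{thm}

For the first application, recall that $X$ has Pisier's property $(\alpha)$ \cite{P1} if, for independent random signs, $\E\|\sum\varepsilon_i\varepsilon_j'x_{ij}\|$ and $\E\|\sum\varepsilon_{ij}x_{ij}\|$ are equivalent uniformly over finite arrays $(x_{ij})$ in $X$.

\begin{co}\label{ideal}
Suppose that $X$ embeds coarsely or uniformly into a Banach lattice of finite cotype, or that a snowflake of $X$ has a bi-Lipschitz embedding into a strictly $\theta$-Hilbertian space. Then $X$ has property $(\alpha)$. If moreover $X$ is a unitary ideal of operators on $\ell_2$, then on finite rank operators its norm is equivalent to the Hilbert--Schmidt norm.
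\end{co}

\begin{co}\label{schatten}
Let $1\leq a<\infty$ and $1<b<\infty$. If $S_a$ embeds coarsely or uniformly into $S_b$, then $a=2$, or $a=b$, or $b<a<2$.
\end{co}

Thus $S_a$, $a\neq2$, has no coarse embedding into any $L_p$ with $p<\infty$, nor into any space with an unconditional basis and finite cotype, although it is uniformly convex for $a>1$. In each case left by Corollary \ref{schatten}, $S_a$ embeds linearly into a noncommutative $L_b$ space (see \cite{J} for $b<a<2$). So the nonlinear embeddings of \cite{MN1} have no counterpart for Schatten classes. As far as we know, Corollary \ref{ideal} was not known even for $S_3$ and the targets $L_p$, $p\geq 3$.

The theorems contain the Hilbertian theory for Banach spaces. If the target is a Hilbert space, we may take $\theta=1$ and, by Schoenberg's theorem, $\alpha$ as small as we please. Theorem \ref{theta}(a) then gives $D(r,r)$, so $X$ embeds linearly into $L_r$ for every $r<p_X$, and we recover the main results of \cite{JR} and \cite{R}. The exponents are sharp. For $q_0>2$, the space $\ell_{q_0}$ fails $D(r,q)$ when $q<q_0$. For $2<a\leq p$, Theorem \ref{theta}(a) shows that the $\alpha$-snowflake of $L_a$ can embed into $L_p$ only if $\alpha\geq a/p$, which for $a<p$ is the exponent attained in \cite{MN1}. We do not prove a converse to Theorem \ref{lattice}. In particular, we do not know whether $X$ must be isomorphic to a subspace of a quasi-Banach lattice of finite concavity.

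As in \cite{JR}, we first pass to a snowflake and then average over translations. Positive definite functions are replaced by Plancherel's theorem and complex interpolation. Interpolating a spectral estimate against a trivial one is a familiar device for vector-valued operators \cite{P3}. Smoothing by random translations is the basic tool of \cite{MN2}, and the use of stable variables goes back to the factorization theory of Nikishin and Maurey. The point of the proof is that the loss caused by interpolation can be absorbed by taking differences of high order, after which the order is lowered again by Marchaud's inequality \cite[Chapter 2]{DL}. There are six steps.

\bigskip

\begin{center}STEP 0: REDUCING TO MAPS OF GROWTH $\alpha$\end{center}

We treat the three assertions together. In Theorem \ref{theta}(b), put $\alpha=1$. In Theorem \ref{lattice}, increase $q_0$ slightly so that $1<q_0<q$, and put $\alpha=\frac12$ and $\theta=1/q_0$. In all cases we then have
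\begin{equation}\label{exponent}
0<\alpha\leq1,\qquad q\theta/2>\alpha.
\end{equation}

We claim that for every $K>0$ there is $R\geq1$ with the following property. For each finite dimensional $E\subset X$ there are a strictly $\theta$-Hilbertian space $Z$ (the given one in Theorem \ref{theta}) and a Borel map $f:E\to Z$ with countable range, such that
\begin{align}
\|f(u)-f(v)\|&\leq(1+\|u-v\|)^\alpha\quad\text{for all }u,v\in E,\label{upper}\\
\|f(u)-f(v)\|&\geq K\quad\text{whenever }\|u-v\|\geq R.\label{lower}
\end{align}

Consider Theorem \ref{theta} first, and ignore measurability for the moment. In case (a), a multiple of the given embedding satisfies (\ref{upper}) and (\ref{lower}) on all of $X$. So does a multiple of a coarse embedding $g$ in case (b), since subdividing the segment $[u,v]$ gives $\|g(u)-g(v)\|\leq\varphi_2(1)(1+\|u-v\|)$. Now let $g$ be a uniform embedding, with modulus of continuity $\omega$. There is $\delta>0$ such that $\|g(u)-g(v)\|\geq\delta$ when $\|u-v\|\geq1$. For small $t>0$, the map $u\mapsto g(tu)/\omega(t)$ satisfies (\ref{upper}) with $\alpha=1$, and (\ref{lower}) with $R=1/t$ and $K=\delta/\omega(t)$. This $K$ tends to infinity as $t\to0$.

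To obtain measurability, choose a Borel map $\pi:E\to E$ with countable range and $\|\pi(u)-u\|\leq\frac12$, and replace $f$ by $\frac12f\circ\pi$. This preserves (\ref{upper}) and changes $(K,R)$ to $(K/2,R+1)$.

In Theorem \ref{lattice}, renorm the target lattice so that its $q_0$-concavity constant is $1$ \cite[1.d.8]{LT}. The case $\alpha=1$ above used nothing about the target. It gives a Borel map $g$ from $E$ into the lattice, with countable range, which satisfies (\ref{upper}) with exponent $1$ and (\ref{lower}) with $K^2$ in place of $K$. Here $R$ does not depend on $E$. The range of $g$ lies in a separable closed sublattice $Y$. Being order continuous, $Y$ can be regarded as a K\"othe function space on a probability space $\Omega$ \cite[1.b.14]{LT}. Let $Z$ be the lattice of complex measurable functions $h$ on $\Omega\times\mathbb{R}$ for which
$$\|h\|_Z=\Big\|\int_{\mathbb{R}}|h(\cdot,t)|^2\,dt\Big\|_Y^{1/2}<\infty.$$
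The lattice $Z$ is $2$-convex with constant $1$. By Minkowski's inequality it is also $2q_0$-concave with constant $1$. Pisier's theorem \cite{P2} states that a function lattice which is $s$-concave and $s/(s-1)$-convex with constants $1$, where $2<s<\infty$, is strictly $(2/s)$-Hilbertian. Hence $Z$ is strictly $(1/q_0)$-Hilbertian. For $y\in Y$, put
$$\sigma(y)(w,t)=\mathbf{1}_{\{t<y(w)\}}-\mathbf{1}_{\{t<0\}}.$$
Then $\|\sigma(y)-\sigma(y')\|_Z=\|y-y'\|_Y^{1/2}$, so $f=\sigma\circ g$ satisfies (\ref{upper}) with $\alpha=\frac12$ and also (\ref{lower}). The claim is proved.

\bigskip

\begin{center}STEP 1\end{center}

In Steps 1--3 we fix $E$, $Z=[Z_0,H]_\theta$, and a map $f$ as above satisfying (\ref{upper}). We also fix a random unit vector $x$ in $E$, taking the values $x_1,\dots,x_m$ with probabilities $p_1,\dots,p_m$.

Let $B_\rho$ be the ball of radius $\rho$ in $E$, and let $|B_\rho|$ be its Lebesgue measure. For a family $(G_i)_{i\leq m}$ of bounded measurable functions from $E$ to $Z$, set
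$$N\big((G_i)_i\big)=\limsup_{\rho\to\infty}\Big(\sum_{i=1}^mp_i\,\frac1{|B_\rho|}\int_{B_\rho}\|G_i(u)\|^2\,du\Big)^{1/2}.$$
This is a seminorm, and it is at most $\max_i\|G_i\|_\infty$. It does not change when each $G_i$ is translated, even by a vector depending on $i$.

Let $\mu_1,\dots,\mu_m$ be signed measures on $E$ of total variation at most $A$, whose Fourier transforms satisfy $\sum_ip_i|\widehat{\mu}_i(\xi)|^2\leq\delta^2$ for all $\xi\in E^*$. We claim that for every bounded measurable $G:E\to Z$,
\begin{equation}\label{multiplier}
N\big((\mu_i*G)_i\big)\leq A^{1-\theta}\delta^\theta\,\|G\|_\infty.
\end{equation}

Give $I=\{1,\dots,m\}$ the measure $(p_i)$, and consider the operator $G\mapsto(\mu_i*G)_i$. From $L_2(E;Z_0)$ to $L_2(I\times E;Z_0)$ its norm is at most $A$. From $L_2(E;H)$ to $L_2(I\times E;H)$ its norm is at most $\delta$, by Plancherel's theorem. Since $L_2(Z)=[L_2(Z_0),L_2(H)]_\theta$ isometrically \cite[Theorem 5.1.2]{BeL}, its norm from $L_2(E;Z)$ to $L_2(I\times E;Z)$ is at most $A^{1-\theta}\delta^\theta$.

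Apply this to $G\mathbf{1}_{B_{\rho+s}}$. On $B_\rho$, the convolution of this function with $\mu_i$ differs from $\mu_i*G$ by at most $|\mu_i|(E\setminus B_s)\|G\|_\infty$. Letting first $\rho\to\infty$ and then $s\to\infty$ gives (\ref{multiplier}).

\bigskip

\begin{center}STEP 2\end{center}

Let $W$ be a random vector in $E$, write $\widehat{W}(\xi)=\E e^{i\xi(W)}$, and assume that for some $\epsilon>0$,
\begin{equation}\label{dominate}
\E\|W\|^\alpha\leq1\qquad\text{and}\qquad|\widehat{W}(\xi)|^2\;\E|\xi(x)|^q\leq\epsilon^q\quad\text{for all }\xi\in E^*.
\end{equation}
Write $\tau_vg(u)=g(u+v)$ and $\Delta_v=\tau_v-1$. For an integer $l\geq1$ and $s>0$, put
$$\omega_l(s)=N\big((\Delta^l_{sx_i}f)_i\big).$$
By (\ref{upper}) these functions are bounded, and
\begin{equation}\label{apriori}
\omega_l(s)\leq2^{l-1}(1+s)^\alpha.
\end{equation}
Let $k=1+\lceil q/2\rceil$. In this step we improve (\ref{apriori}) to
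\begin{equation}\label{high}
\omega_k(s)\leq C(1+\epsilon s)^\alpha\quad\text{for all }s>0,
\end{equation}
where $C$ depends only on $\alpha$, $\theta$ and $q$.

Let $P_tg(u)=\E\,g(u+tW)$. This is defined for measurable functions which grow at most like $\|u\|^\alpha$, and it commutes with translations. For $t\geq1$, the function $G_t=f-P_tf$ is bounded:
$$\|G_t\|_\infty\leq\E(1+t\|W\|)^\alpha\leq2t^\alpha.$$
Fix $s$, and put $t_j=2^j(1+\epsilon s)$ and $\Pi_j=P_{t_0}P_{t_1}\cdots P_{t_j}$ for $j\geq0$. For every $J$,
\begin{equation}\label{telescope}
f=G_{t_0}+\sum_{j=0}^{J-1}\Pi_jG_{t_{j+1}}+\Pi_Jf.
\end{equation}

Let $l$ be $k-1$ or $k$, so that $2l\geq q$ and $|e^{it}-1|^{2l}\leq4^l|t|^q$ for all real $t$. The operator $\Delta^l_{sx_i}\Pi_j$ is convolution with a measure $\mu_i$ of total variation at most $2^l$. Applying (\ref{dominate}) to the functional $t_j\xi$, we get
\begin{equation*}
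\begin{split}
\sum_ip_i|\widehat{\mu}_i(\xi)|^2&\leq|\widehat{W}(t_j\xi)|^2\;\E\big|e^{is\xi(x)}-1\big|^{2l}\\
&\leq4^l\Big(\frac{s}{t_j}\Big)^q|\widehat{W}(t_j\xi)|^2\;\E|t_j\xi(x)|^q\\
&\leq4^l\Big(\frac{\epsilon s}{t_j}\Big)^q\leq4^l\,2^{-jq}.
\end{split}
\end{equation*}
So by (\ref{multiplier}), for every bounded measurable $G$,
\begin{equation}\label{decay}
N\big((\Delta^l_{sx_i}\Pi_jG)_i\big)\leq2^l\,2^{-jq\theta/2}\,\|G\|_\infty.
\end{equation}

Now apply $\Delta^k_{sx_i}$ to (\ref{telescope}). For the last term we have $\Delta^k_{sx_i}\Pi_Jf=\Delta^{k-1}_{sx_i}\Pi_J(\Delta_{sx_i}f)$, and each of the $m$ functions $\Delta_{sx_h}f$ is bounded. Therefore (\ref{decay}) with $l=k-1$ gives
$$N\big((\Delta^k_{sx_i}\Pi_Jf)_i\big)\leq\sum_{h=1}^mN\big((\Delta^{k-1}_{sx_i}\Pi_J\Delta_{sx_h}f)_i\big)\longrightarrow0\quad\text{as }J\to\infty.$$
For the terms of the sum we use (\ref{decay}) with $l=k$. We obtain
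$$\omega_k(s)\leq2^{k+1}t_0^\alpha\Big(1+\sum_{j=0}^\infty2^{-jq\theta/2}\,2^{(j+1)\alpha}\Big).$$
The series converges by (\ref{exponent}), and (\ref{high}) follows.

\bigskip

\begin{center}STEP 3\end{center}

We now lower the order of the differences, by Marchaud's argument. For $l\geq1$ we have $\Delta_{2v}^l=(\tau_v+1)^l\Delta_v^l$. Also $(\tau+1)^l-2^l=(\tau-1)Q(\tau)$, where $Q$ is a polynomial whose coefficients are non-negative and add up to $l2^{l-1}$. Thus
$$2^l\Delta_v^l=\Delta_{2v}^l-Q(\tau_v)\Delta_v^{l+1}.$$
The translation invariance of $N$ gives $\omega_l(s)\leq2^{-l}\omega_l(2s)+\frac l2\,\omega_{l+1}(s)$. By iteration, for every $n$,
\begin{equation}\label{marchaud}
\omega_l(s)\leq2^{-ln}\omega_l(2^ns)+\frac l2\sum_{j=0}^{n-1}2^{-lj}\omega_{l+1}(2^js).
\end{equation}
Suppose that $l>\alpha$. By (\ref{apriori}), the first term on the right tends to $0$ as $n\to\infty$. Hence a bound $C(1+\epsilon s)^\alpha$ for $\omega_{l+1}$ gives the same bound for $\omega_l$, with $C$ multiplied by $\frac l2(1-2^{\alpha-l})^{-1}$.

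Starting from (\ref{high}), we descend in this way to $l=1$ if $\alpha<1$. If $\alpha=1$ we descend to $l=2$, and then use (\ref{marchaud}) once more with $n$ finite. The outcome is a constant $C_0$, depending only on $\alpha$, $\theta$ and $q$, such that (\ref{dominate}) implies
\begin{align}
\omega_1(s)&\leq C_0(1+\epsilon s)^\alpha&&\text{if }\alpha<1,\label{sub}\\
\omega_1(s)&\leq2^{-n}\omega_1(2^ns)+C_0(1+n\epsilon s)&&\text{if }\alpha=1,\label{lin}
\end{align}
for all $s>0$ and $n\geq1$.

\bigskip

\begin{center}STEP 4\end{center}

We prove the theorems. Take $K=2C_0+5$ in Step 0, and let $R$ be the corresponding number. Neither depends on $E$. Since the $x_i$ are unit vectors, (\ref{lower}) gives
\begin{equation}\label{far}
\omega_1(R)\geq2C_0+5.
\end{equation}

First let $\alpha<1$; this covers Theorem \ref{lattice} and Theorem \ref{theta}(a). By (\ref{sub}) and (\ref{far}), condition (\ref{dominate}) can hold only if $\epsilon>1/R$.

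H\"older's inequality shows that $D(r,q)$ implies $D(r',q)$ for $r'<r$. So we may assume that $\alpha<r<p_X$. Let $(x_i)$ and $(y_j)$ be families of nonzero vectors satisfying (\ref{scalar}), normalized so that $\sum_j\|y_j\|^r=1$, and let $E$ be their span. Put
$$M=\Big(\sum_i\|x_i\|^q\Big)^{1/q},\qquad\psi(\xi)=\sum_j|\xi(y_j)|^r.$$
Let $x$ take the value $x_i/\|x_i\|$ with probability $\|x_i\|^q/M^q$. Then (\ref{scalar}) says that
$$\E|\xi(x)|^q\leq M^{-q}\psi(\xi)^{q/r}.$$

Let $\eta_j$ be independent random variables with $\E e^{it\eta_j}=e^{-|t|^r}$. Because $r<p_X$, the space $X$ has stable type $r$ \cite[Chapter 9]{LeT}. That is, there is $T$, depending only on $X$, $r$ and $\alpha$, such that $\E\|\sum_j\eta_jy_j\|^\alpha\leq T^\alpha$. Put $W=T^{-1}\sum_j\eta_jy_j$. Then $\E\|W\|^\alpha\leq1$, and
$$|\widehat{W}(\xi)|^2\;\E|\xi(x)|^q\leq M^{-q}\,\psi(\xi)^{q/r}e^{-2\psi(\xi)/T^r}\leq\Big(\frac{C_1T}{M}\Big)^q,$$
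where $C_1=\sup_{t>0}t^{1/r}e^{-2t/q}$. So (\ref{dominate}) holds with $\epsilon=C_1T/M$. It follows that $M\leq C_1TR$, which is (\ref{vector}).

Now let $\alpha=1$. We prove Theorem \ref{theta}(b) with $c=1/(5R^2)$. The hypothesis is (\ref{dominate}) with $\epsilon=c/\log d$. Put $n=\lceil\log_2d\rceil$. Then $n\leq3\log d$, so $n\epsilon R\leq1$, and (\ref{lin}) and (\ref{far}) give
$$\omega_1(2^nR)\geq5\cdot2^n.$$

Let $F(u)$ be the average of $f$ over the ball $u+B_d$. Then $\|F-f\|_\infty\leq1+d\leq2\cdot2^n$. Consequently, with $t=2^nR$,
\begin{equation}\label{smooth}
N\big((\Delta_{tx_i}F)_i\big)\geq2^n=t/R.
\end{equation}
We use Begun's lemma \cite{B}: if a measurable map on a $d$-dimensional normed space satisfies $\|f(u)-f(v)\|\leq\|u-v\|+\eta$, then its average over balls of radius $\rho$ is Lipschitz with constant $1+d\eta/(2\rho)$. Thus $F$ is $\frac32$-Lipschitz.

The space $Z$ is reflexive, so $F$ has a derivative $F'(u)$ at almost every $u$ \cite[Chapter 6]{BL}, and $\|F'(u)\|\leq\frac32$. For almost every $u$,
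$$\|\Delta_{tx_i}F(u)\|^2\leq t\int_0^t\|F'(u+sx_i)x_i\|^2\,ds.$$
Average this over $B_\rho$ and over $i$, and let $\rho\to\infty$. The translations by $sx_i$ have no effect in the limit, so
$$N\big((\Delta_{tx_i}F)_i\big)^2\leq t^2\,\mathop{\rm ess\,sup}_{u\in E}\;\E\|F'(u)x\|^2.$$
By (\ref{smooth}), there is a point $u$ at which $\E\|F'(u)x\|^2\geq1/(2R^2)$. The map $L=\frac23F'(u)$ has $\|L\|\leq1$ and $\E\|Lx\|^2\geq2/(9R^2)\geq c$. Both theorems are proved.

\bigskip

\begin{center}STEP 5\end{center}

It remains to derive the corollaries. We use the standard consequence of Bonami's inequality that, on scalar polynomials of degree at most $3$ in independent random signs, all $L_p$ norms with $0<p<\infty$ are equivalent, with constants depending only on the exponents.

Under the hypotheses of Corollary \ref{ideal}, $X$ has $D(r,q)$ for some $r<1<q$. Let $x$ and $y$ be $X$-valued polynomials of degree at most $3$ in random signs, with $\E\,\xi(x)^2=\E\,\xi(y)^2$ for all $\xi\in X^*$. Then $\|\xi(x)\|_{L_q}\leq C\|\xi(y)\|_{L_r}$ for all $\xi$, and $D(r,q)$ gives
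\begin{equation}\label{chaos}
\E\|x\|\leq C'\,\E\|y\|.
\end{equation}
Taking for $x$ and $y$ the sums $\sum\varepsilon_i\varepsilon_j'x_{ij}$ and $\sum\varepsilon_{ij}x_{ij}$, in either order, we obtain property $(\alpha)$.

Let $n$ be a power of $4$, and let $h_1,\dots,h_n$ be an orthonormal basis of $\mathbb{R}^n$ all of whose entries are $\pm n^{-1/2}$. Let $U$ and $V$ be diagonal matrices of random signs and let $\varepsilon_i$ be random signs, all independent. For $\lambda\in\mathbb{R}^n$, put
$$w_i=(Uh_i)(Vh_i)^T,\qquad x_\lambda=\sum_{i=1}^n\lambda_i\varepsilon_iw_i.$$
The singular values of $x_\lambda$ are the numbers $|\lambda_i|$. Identify a functional $\xi$ on the real $n\times n$ matrices with a matrix, and write $\|\xi\|_2$ for its Hilbert--Schmidt norm. Then
$$\xi(x_\lambda)=\sum_{i,s,t}\lambda_i\,h_i(s)h_i(t)\,\xi_{st}\;\varepsilon_iU_{ss}V_{tt}$$
is a polynomial of degree $3$ in the signs, and
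\begin{equation}\label{variance}
\big(\E\,\xi(x_\lambda)^2\big)^{1/2}=\|\lambda\|_2\,\|\xi\|_2/n.
\end{equation}
So if $X$ is a unitary ideal, (\ref{chaos}) shows that $\|x_\lambda\|_X\leq C'\|x_{\lambda'}\|_X$ whenever $\|\lambda\|_2=\|\lambda'\|_2$. Comparing each $\lambda$ with $(\|\lambda\|_2,0,\dots,0)$ in both directions proves Corollary \ref{ideal}.

For Corollary \ref{schatten}, suppose that $a\neq2$ and that $S_a$ embeds coarsely or uniformly into $S_b$. Fix $q$ as in Theorem \ref{theta}(b). Let $E\subset S_a$ be the space of real $n\times n$ matrices, so that $d=n^2$. Below, $C$ denotes constants which do not depend on $n$. Put $k=n$ if $a<2$, and $k=\sqrt n$ if $a>2$. Let $A$ be a uniformly random $k$-element subset of $\{1,\dots,n\}$, independent of the signs, and let
$$x=k^{-1/a}\sum_{i\in A}\varepsilon_iw_i.$$
This is a unit vector of $S_a$. By (\ref{variance}), applied for each fixed $A$,
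\begin{equation}\label{moment}
\big(\E|\xi(x)|^q\big)^{1/q}\leq C\,k^{\frac12-\frac1a}\,\|\xi\|_2/n.
\end{equation}
We choose $W$ separately in the two cases.

\begin{itemize}
\item If $a<2$, let $\ell=\lceil q/2\rceil$ and $W=(\ell n)^{-1}\sum_{j=1}^\ell g_j(g_j')^T$, where the $g_j$ and $g_j'$ are independent standard Gaussian vectors in $\mathbb{R}^n$. Then $\E\|W\|_a\leq1$. If $\sigma_s$ are the singular values of $\xi$, then
$$|\widehat{W}(\xi)|^2=\prod_s\Big(1+\frac{\sigma_s^2}{\ell^2n^2}\Big)^{-\ell}\leq\Big(1+\frac{\|\xi\|_2^2}{\ell^2n^2}\Big)^{-\ell}.$$
Together with (\ref{moment}), this gives (\ref{dominate}) with $\epsilon=Cn^{\frac12-\frac1a}$.

\item If $a>2$, let $W=\frac12n^{-\frac12-\frac1a}\,\Gamma$, where $\Gamma$ is a standard Gaussian $n\times n$ matrix. The expected operator norm of $\Gamma$ is at most $2\sqrt n$, so $\E\|W\|_a\leq1$. Here $|\widehat{W}(\xi)|^2=\exp(-\frac14n^{-1-\frac2a}\|\xi\|_2^2)$, and (\ref{dominate}) holds with $\epsilon=C(k/n)^{\frac12-\frac1a}$.
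\end{itemize}

In both cases $\epsilon\log d\to0$ as $n\to\infty$. So for large $n$, Theorem \ref{theta}(b) provides a linear contraction $L:E\to S_b$ with $\E\|Lx\|_b^2\geq c$. Fix values of $U$ and $V$ for which this inequality holds conditionally, and put $z_i=Lw_i$. Then
\begin{equation}\label{linear}
\|z_i\|_b\leq1,\qquad\Big\|\sum_{i=1}^n\pm z_i\Big\|_b\leq n^{1/a},\qquad\E\Big\|\sum_{i\in A}\varepsilon_iz_i\Big\|_b^2\geq c\,k^{2/a}.
\end{equation}
What is left is linear. The space $S_b$ has type $\min\{b,2\}$ and cotype $\beta=\max\{b,2\}$ \cite{TJ}.

If $a<2$, then $k=n$, and the type inequality gives $n^{1/a}\leq Cn^{1/\min\{b,2\}}$. Hence $b\leq a$.

If $a>2$, split $\{1,\dots,n\}$ at random into $n/k$ sets of size $k$, and apply the cotype inequality to the sums of $\varepsilon_iz_i$ over these sets. By (\ref{linear}) we get $(n/k)\,k^{\beta/a}\leq Cn^{\beta/a}$. So $\beta\geq a$, that is, $b\geq a$. Naor and Schechtman \cite{NS} proved that for $b\geq2$ and any $z_1,\dots,z_n\in S_b$,
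$$\E\Big\|\sum_{i\in A}\varepsilon_iz_i\Big\|_b^b\leq C_b\Big(\frac kn\sum_{i=1}^n\|z_i\|_b^b+\Big(\frac kn\Big)^{b/2}\,\E\Big\|\sum_{i=1}^n\varepsilon_iz_i\Big\|_b^b\Big).$$
With (\ref{linear}), this yields
$$k^{b/a}\leq C\Big(k+k^{b/a}\,(k/n)^{\frac b2-\frac ba}\Big).$$
The last term is $o(k^{b/a})$, because $a>2$ and $k=\sqrt n$. Therefore $b\leq a$, and so $a=b$. This proves Corollary \ref{schatten}.

\begin{thebibliography}{9999}

\bibitem[AMM]{AMM} I.~Aharoni, B.~Maurey, and B.~S.~Mityagin,
Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces,
Israel J. Math. 52 (1985), 251--265.

\bibitem[B]{B} B.~Begun,
A remark on almost extensions of Lipschitz functions,
Israel J. Math. 109 (1999), 151--155.

\bibitem[BL]{BL} Y.~Benyamini and J.~Lindenstrauss,
Geometric Nonlinear Functional Analysis,
Amer. Math. Soc., Providence, RI (2000).

\bibitem[BeL]{BeL} J.~Bergh and J.~L\"ofstr\"om,
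Interpolation Spaces: An Introduction,
Springer-Verlag (1976).

\bibitem[CN]{CN} P.~G.~Casazza and N.~J.~Nielsen,
A Gaussian average property of Banach spaces,
Illinois J. Math. 41 (1997), 559--576.

\bibitem[DL]{DL} R.~A.~DeVore and G.~G.~Lorentz,
Constructive Approximation,
Springer-Verlag (1993).

\bibitem[EMN]{EMN} A.~Eskenazis, M.~Mendel, and A.~Naor,
Nonpositive curvature is not coarsely universal,
Invent. Math. 217 (2019), 833--886.

\bibitem[GL]{GL} Y.~Gordon and D.~R.~Lewis,
Absolutely summing operators and local unconditional structures,
Acta Math. 133 (1974), 27--48.

\bibitem[JR]{JR} W.~B.~Johnson and N.~L.~Randrianarivony,
$\ell_p$ ($p>2$) does not coarsely embed into a Hilbert space,
Proc. Amer. Math. Soc. 134 (2006), 1045--1050.

\bibitem[J]{J} M.~Junge,
Embeddings of non-commutative $L_p$-spaces into non-commutative $L_1$-spaces, $1<p<2$,
Geom. Funct. Anal. 10 (2000), 389--406.

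\bibitem[K]{K} N.~J.~Kalton,
Coarse and uniform embeddings into reflexive spaces,
Q. J. Math. 58 (2007), 393--414.

\bibitem[LeT]{LeT} M.~Ledoux and M.~Talagrand,
Probability in Banach Spaces,
Springer-Verlag (1991).

\bibitem[LP]{LP} J.~Lindenstrauss and A.~Pe{\l}czy\'nski,
Absolutely summing operators in $\mathcal{L}_p$-spaces and their applications,
Studia Math. 29 (1968), 275--326.

\bibitem[LT]{LT} J.~Lindenstrauss and L.~Tzafriri,
Classical Banach Spaces II: Function Spaces,
Springer-Verlag (1979).

\bibitem[MN1]{MN1} M.~Mendel and A.~Naor,
Euclidean quotients of finite metric spaces,
Adv. Math. 189 (2004), 451--494.

\bibitem[MN2]{MN2} M.~Mendel and A.~Naor,
Metric cotype,
Ann. of Math. 168 (2008), 247--298.

\bibitem[NS]{NS} A.~Naor and G.~Schechtman,
Metric $X_p$ inequalities,
Forum Math. Pi 4 (2016), e3.

\bibitem[P1]{P1} G.~Pisier,
Some results on Banach spaces without local unconditional structure,
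Compositio Math. 37 (1978), 3--19.

\bibitem[P2]{P2} G.~Pisier,
Some applications of the complex interpolation method to Banach lattices,
J. Analyse Math. 35 (1979), 264--281.

\bibitem[P3]{P3} G.~Pisier,
Complex interpolation between Hilbert, Banach and operator spaces,
Mem. Amer. Math. Soc. 208 (2010), no. 978.

\bibitem[R]{R} N.~L.~Randrianarivony,
Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space,
Proc. Amer. Math. Soc. 134 (2006), 1315--1317.

\bibitem[TJ]{TJ} N.~Tomczak-Jaegermann,
The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$ ($1\leq p<\infty$),
Studia Math. 50 (1974), 163--182.

\end{thebibliography}
\end{document}
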